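\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=72pt]{geometry}

\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}
\def\Gr{\mathrm{Gr}}
\def\Sym{\mathrm{Sym}}
\def\scal{\mathrm{scal}}
\def\tr{\operatorname{tr}}
\def\av{\operatorname{av}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Question}[Lemma]{Question}

\title[Uniformization of quaternion-K\"ahler manifolds]{On characteristic numbers and uniformization of quaternion-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

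\begin{document}

\begin{abstract}
We prove an inequality between the characteristic numbers of a compact quaternion-K\"ahler manifold of negative scalar curvature and dimension at least $8$. Equality holds if and only if the manifold is locally symmetric, of any rank. No assumption on the sectional curvature or the fundamental group is needed. In particular, the converse of Hirzebruch's proportionality theorem holds for these manifolds. For quaternion-K\"ahler orbifolds of positive scalar curvature we prove the opposite inequality, with the same equality case.

\medskip
\noindent 2020 {\it Mathematics Subject Classification}: 53C26, 53C35, 57R20.

\noindent {\it Keywords}: quaternion-K\"ahler manifolds, Miyaoka--Yau inequality, Wolf spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniformization by characteristic numbers}
By Hirzebruch's proportionality theorem \cite{Hir}, the characteristic numbers of a compact locally symmetric space of noncompact type are proportional to those of its compact dual. The best known converse is the equality case of the Miyaoka--Yau inequality. A compact K\"ahler--Einstein manifold of negative scalar curvature and complex dimension $n\geq2$ satisfies
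\[
(-1)^n\int_M\big(2(n+1)c_2-nc_1^2\big)c_1^{n-2}\geq0,
\]
with equality exactly for quotients of the ball \cite{Yau}. The left hand side measures the $L^2$-distance of the curvature tensor from that of the ball. This argument is tied to rank one, because in higher rank the model curvature tensor is not invariant under the structure group. Accordingly, Simpson's uniformization theorem in higher rank \cite{Sim} takes a reduction of the structure group as part of its hypothesis.

\subsection{Quaternion-K\"ahler manifolds}
Throughout, $M$ is connected and of dimension $4n\geq8$. A metric on $M$ is \emph{quaternion-K\"ahler} if its holonomy lies in $\Sp(1)\cdot\Sp(n)$, and we always assume that its constant scalar curvature is nonzero. The symmetric examples are the compact Wolf spaces and their noncompact duals. Apart from $\H P^n$ and $\H H^n$, they all have rank at least two, see \cite[Ch.~14]{Bes}.

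In positive scalar curvature, LeBrun and Salamon conjectured that the Wolf spaces are the only compact manifolds of this kind, and proofs have recently appeared in \cite{OAI,HLW}. There are, however, many compact orbifolds which are not locally symmetric \cite{GL}. In negative scalar curvature it is unknown whether every compact manifold is locally symmetric. Corlette's Bochner formula \cite{Cor} yields rigidity under hypotheses on the fundamental group. On the side of characteristic numbers, the $L^2$-distance of the curvature tensor from that of $\H P^n$ or $\H H^n$ is a topological quantity, as in the K\"ahler case, see \cite[Sec.~7]{Sal}. This again singles out rank one and leaves the following question.

\begin{Question}\label{question}
Do the characteristic numbers of a compact quaternion-K\"ahler manifold of negative scalar curvature determine whether it is locally symmetric?
\end{Question}

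To our knowledge, this was open for every model of higher rank. We show that the answer is yes, and that one equation detects all models at once.

\subsection{The inequality}
Let $Q\subset\mathrm{End}(TM)$ be the rank three bundle of the quaternionic structure, let $u=\frac14p_1(Q)$, and let $p_1,p_2$ be the Pontryagin classes of $M$. The class $u$ is represented by a positive multiple of the Kraines form, so $\int_Mu^n\neq0$.

\begin{Definition}
Consider the real cohomology classes
\[
P_1=\tfrac12p_1-(n-1)u,\qquad
P_2=\tfrac94p_1^2-2p_2-(5n+1)p_1u+(5n^2+7)u^2
\]
and the ratios $m_j(M)=\int_MP_ju^{n-j}\big/\int_Mu^n$ for $j=1,2$. The \emph{defect} of $M$ is
\[
\D(M)=15(2n+1)\,m_1^2-2(n+2)\,m_1-3(2n-1)\,m_2 .
\]
\end{Definition}

The defect depends only on the homotopy class of the underlying $\Sp(1)\cdot\Sp(n)$-structure. We write $\av(f)$ for the mean value of a function on $M$ and use the full tensor norm on tensors.

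\begin{Theorem}\label{thm:negative}
Every compact quaternion-K\"ahler manifold $(M^{4n},g)$ of negative scalar curvature satisfies $\D(M)\geq0$, with equality if and only if $g$ is locally symmetric. More precisely, if $\scal=-16n(n+2)$, then
\[
\av\big(|\nabla R|^2\big)\leq256\,n(2n+1)\,\D(M).
\]
\end{Theorem}

\begin{Corollary}\label{cor:hirzebruch}
A compact quaternion-K\"ahler manifold of negative scalar curvature is locally symmetric if and only if its numbers $m_1,m_2$ are those of a compact Wolf space of the same dimension.
\end{Corollary}

In higher rank, the reduction of the holonomy group is thus a consequence of the numerical condition. The defect also has a gap.

\begin{Theorem}\label{thm:gap}
If a compact quaternion-K\"ahler manifold $M^{4n}$ of negative scalar curvature is not locally symmetric, then $\D(M)\geq-2n\,m_1(M)>0$.
\end{Theorem}

Wolf spaces of higher rank have $m_1<0$. For these models, Corollary \ref{cor:hirzebruch} therefore remains true if $(m_1,m_2)$ is merely sufficiently close to the model value. In positive scalar curvature the sign is reversed.

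\begin{Theorem}\label{thm:positive}
Every compact quaternion-K\"ahler orbifold of positive scalar curvature satisfies $\D(M)\leq0$, with equality if and only if it is locally symmetric.
\end{Theorem}

These results do not decide whether compact non-symmetric manifolds of negative scalar curvature exist. They reduce that problem to the vanishing of one topological invariant.

\subsection{Method and related work}
The proofs rest on a single integral formula, Proposition \ref{prop:main}. It is modelled on Rozansky--Witten theory for hyper-K\"ahler manifolds \cite{RW} and on the formula of Hitchin and Sawon \cite{HS}, which expresses the $L^2$-norm of the curvature through the volume and $\hat A^{1/2}$. The class $P_2$ is a multiple of the degree $8$ part of $\hat A^{1/2}$ for the bundle $H\oplus E$ introduced below.

The hyper-K\"ahler formula uses the IHX relation and the multiplicativity of graph invariants. Both fail when the scalar curvature is nonzero. In Section \ref{sec:baston} we show that the error in the IHX relation is a characteristic number plus a multiple of $\|\nabla R\|_{L^2}^2$, and that the error in multiplicativity has a definite sign. The tools are Baston's second order operator \cite{Bas} and the argument from the almost-Schur lemma of De Lellis and Topping \cite{DT}. In Section \ref{sec:numbers} we find that the two errors enter the defect with the same sign.

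\section{The Baston operator and the curvature tensor}\label{sec:baston}

From now on, $M$ is a compact quaternion-K\"ahler manifold or orbifold, scaled so that
\[
\scal=-8\kappa\,n(n+2),\qquad\kappa=\pm2 .
\]
Thus $\kappa=2$ is the case of negative scalar curvature. We put $\Delta=-\nabla^*\nabla$. Integration by parts, elliptic theory and Chern--Weil theory apply to orbifolds without change.

\subsection{Conventions}
We use the formalism of \cite{Sal}. Locally $TM^\C=H\otimes E$, where $H$ and $E$ are associated to the standard representations of $\Sp(1)$ and $\Sp(n)$ and carry symplectic forms $\varepsilon$ and $\sigma$. Choose unitary frames $h_A$ and $e_a$ in which $\varepsilon_{AB}$ and $\sigma_{ab}$ are the standard symplectic matrices, with $\varepsilon_{12}=1$. For $z_{Aa}=h_A\otimes e_a$ we have $g(z_{Aa},z_{Bb})=\varepsilon_{AB}\sigma_{ab}$. Repeated indices are summed, and $\nabla_{Aa}=\nabla_{z_{Aa}}$.

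The curvature tensor splits as $R=R_0+W$, where $R_0$ is parallel and equal to the curvature tensor of $\H H^n$ or $\H P^n$, and $W$ is given by a section $w$ of $\Sym^4E^*$ \cite[Sec.~3]{Sal}. Explicitly,
\begin{equation}\label{eq:curv}
R(z_{Aa},z_{Bb})=\sigma_{ab}\,r_{AB}\otimes1+\varepsilon_{AB}\,1\otimes r_{ab},
\end{equation}
where
\[
r_{AB}h_C=\kappa(\varepsilon_{AC}h_B+\varepsilon_{BC}h_A),\qquad
r_{ab}e_c=\kappa(\sigma_{ac}e_b+\sigma_{bc}e_a)+W_{ab}e_c,
\]
and $\sigma(W_{ab}e_c,e_d)=w_{abcd}$. The second Bianchi identity says that $\nabla_{Aa}w_{bcde}$ is symmetric in $a,b,c,d,e$.

Every even tensor power of $E^*$ has a real structure. Contraction of corresponding indices with $\sigma$ defines a symmetric bilinear form $\langle\cdot,\cdot\rangle$ on it, which is positive definite on real elements. The tensors $\sigma$ and $w$ are real, and all sections below are taken to be real. We have $|\nabla R|^2=4|\nabla w|^2$.

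\subsection{The Baston operator}
Let $V$ be the trivial line bundle or $\Sym^4E^*$. For sections $\theta,\theta'$ of $\Lambda^2E^*\otimes V$ we put
\[
\tr\theta=\sigma_{ab}\theta_{ab},\qquad
q(\theta,\theta')=\langle\tr\theta,\tr\theta'\rangle-2\langle\theta,\theta'\rangle,\qquad q(\theta)=q(\theta,\theta).
\]
If $\theta_0$ is the trace-free part of $\theta$ and $s$ is a section of $V$, then
\begin{equation}\label{eq:q}
q(\theta)=\big(1-\tfrac1n\big)|\tr\theta|^2-2|\theta_0|^2,\qquad
q(\theta,\sigma s)=2(n-1)\langle\tr\theta,s\rangle .
\end{equation}
We call $\theta$ \emph{closed} if
\begin{equation}\label{eq:closed}
\nabla_{Aa}\theta_{bc}+\nabla_{Ab}\theta_{ca}+\nabla_{Ac}\theta_{ab}=0 .
\end{equation}
Contracting with $\sigma_{ab}$ shows that a closed section satisfies
\begin{equation}\label{eq:div}
\sigma_{ab}\nabla_{Aa}\theta_{bc}=-\tfrac12\nabla_{Ac}\tr\theta .
\end{equation}
On tensor powers of $E^*$ let $L_{ab}=\varepsilon_{AB}\nabla^2_{Aa,Bb}$. Then $\sigma_{ab}L_{ab}=\Delta$, and \eqref{eq:curv} gives
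\begin{equation}\label{eq:L}
L_{ab}+L_{ba}=2r_{ab}.
\end{equation}
For a section $s$ of $V$ we define
\[
(\eta s)_{ab}=\tfrac12(L_{ab}-L_{ba})s,\qquad \B s=\eta s+2\kappa\,\sigma s .
\]
Thus $\eta s$ is the $\Sp(1)$-invariant part of the symmetric Hessian, and $\B$ is the operator of \cite{Bas}. The traces are $\tr\eta s=\Delta s$ and $\tr\B s=\Delta s+4\kappa ns$.

In the next lemma, part (i) goes back to \cite{Bas}, and for functions the first formula in (iii) is a form of the Bochner formula of \cite{Cor}. We give the proof because the constants matter.

\begin{Lemma}\label{lem:baston}
Let $s$ be a section of $V$.
\begin{itemize}
\item[(i)] The section $\B s$ is closed.
\item[(ii)] If $\theta$ is closed, then $\int_Mq(\theta,\eta s)=0$.
\item[(iii)] We have
\[
\int_Mq(\eta s)=4\kappa(n-1)\int_M|\nabla s|^2,\qquad
\int_Mq(\B s)=4\kappa(n-1)\int_M\big(4\kappa n|s|^2-|\nabla s|^2\big).
\]
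\end{itemize}
\end{Lemma}

\begin{proof}
(i) Since $h_1$ can be any unit vector of $H$, it is enough to check \eqref{eq:closed} for $A=1$. As $r_{bc}$ is symmetric in $b,c$, we have $(\eta s)_{bc}=\nabla^2_{1b,2c}s-\nabla^2_{1c,2b}s$. The endomorphism $R(z_{1a},z_{1b})=\sigma_{ab}r_{11}\otimes1$ acts trivially on $E$ and $V$, and $r_{11}h_2=2\kappa h_1$. Summing cyclically over $a,b,c$, we get
\[
\sum_{\rm cyc}\nabla_{1a}(\eta s)_{bc}=\sum_{\rm cyc}\big(R(z_{1a},z_{1b})\nabla s\big)(z_{2c})=-2\kappa\sum_{\rm cyc}\sigma_{ab}\nabla_{1c}s .
\]

(ii) Integration by parts and \eqref{eq:div} give
\begin{align*}
\int_M\langle\theta,\eta s\rangle
&=-\int_M\varepsilon_{CD}\sigma_{bd}\langle\sigma_{ac}\nabla_{Cc}\theta_{ab},\nabla_{Dd}s\rangle\\
&=-\frac12\int_M\langle\nabla\tr\theta,\nabla s\rangle
=\frac12\int_M\langle\tr\theta,\Delta s\rangle .
\end{align*}

(iii) By (i) and (ii), $\int_Mq(\B s,\eta s)=0$. Hence $\int_Mq(\eta s)=-2\kappa\int_Mq(\eta s,\sigma s)$ and $\int_Mq(\B s)=2\kappa\int_Mq(\B s,\sigma s)$. Now apply \eqref{eq:q}.
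\end{proof}

The following vanishing statement is needed only for Theorem \ref{thm:positive}.

\begin{Lemma}\label{lem:vanishing}
If $\kappa<0$, then every closed trace-free section $\theta$ of $\Lambda^2E^*$ is zero.
\end{Lemma}

\begin{proof}
Apply $\varepsilon_{DA}\sigma_{da}\nabla_{Dd}$ to \eqref{eq:closed}. This gives
\[
\Delta\theta_{bc}=-\sigma_{da}\big(L_{db}\theta_{ca}-L_{dc}\theta_{ba}\big).
\]
By \eqref{eq:div} we have $\sigma_{da}L_{bd}\theta_{ca}=0$. So \eqref{eq:L} allows us to replace $L_{db}$ by $2r_{db}$, and likewise $L_{dc}$ by $2r_{dc}$. Since $\sigma_{da}r_{db}e_a=\kappa(2n+1)e_b$ and $\tr\theta=0$,
\[
\sigma_{da}(r_{db}\theta)_{ca}=-\sigma_{da}\theta(r_{db}e_c,e_a)-\kappa(2n+1)\theta_{cb}
=2n\kappa\,\theta_{bc}-\sigma_{da}\theta(W_{db}e_c,e_a).
\]
The last term is symmetric in $b,c$ and cancels. Therefore $\nabla^*\nabla\theta=8n\kappa\,\theta$, which forces $\theta=0$.
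\end{proof}

\subsection{Two quadratic expressions in the curvature}
We identify $\Sym^4E^*$ with quartic polynomials in $v\in E$, and an index $v$ stands for insertion of this vector. Define sections $\Theta$ of $\Lambda^2E^*$ and $\xi$ of $\Lambda^2E^*\otimes\Sym^4E^*$ by
\[
\Theta_{ab}=\sigma_{cc'}\sigma_{dd'}\sigma_{ee'}\,w_{acde}\,w_{bc'd'e'},\qquad
\xi_{ab}(v)=6\,\sigma_{cd}\,w_{avvc}\,w_{bvvd}.
\]
Then $\tr\Theta=|w|^2$. We abbreviate $S=\av(|w|^2)$.

\begin{Proposition}\label{prop:theta}
The number $T=\av(q(\Theta))-(1-\frac1n)S^2$ satisfies $\kappa T\leq0$. If $M$ is locally symmetric, then $T=0$.
\end{Proposition}

\begin{proof}
By the Bianchi identity, each of the two terms of $\nabla_{Ac}\Theta_{ab}$ is symmetric in two of the indices $a,b,c$. So $\Theta$ is closed, and so is $\Theta^\circ=\Theta-\frac S{2n}\sigma$. The trace of $\Theta^\circ$ has mean value zero, and $T=\av(q(\Theta^\circ))$ by \eqref{eq:q}.

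Let $\kappa>0$. As in \cite{DT}, solve $\Delta f=\tr\Theta^\circ$. Then $\Theta^\circ-\eta f$ is trace-free, so \eqref{eq:q} and Lemma \ref{lem:baston} give
\[
0\geq\av\big(q(\Theta^\circ-\eta f)\big)=T+4\kappa(n-1)\av\big(|df|^2\big)\geq T .
\]

Let $\kappa<0$. Then $\Delta+4\kappa n$ is invertible, and we solve $\Delta f+4\kappa nf=\tr\Theta^\circ$. The section $\Theta^\circ-\B f$ is closed and trace-free, hence zero by Lemma \ref{lem:vanishing}. By Lemma \ref{lem:baston}(iii),
\[
T=4\kappa(n-1)\av\big(4\kappa nf^2-|df|^2\big)\geq0 .
\]

Finally, if $M$ is locally symmetric, then $\varepsilon\otimes\Theta$ is a parallel symmetric $2$-tensor. A quaternion-K\"ahler metric of nonzero scalar curvature is locally irreducible \cite[Thm.~14.45]{Bes}. So this tensor is a constant multiple of $g$, and $\Theta^\circ=0$.
\end{proof}

The next formula replaces the IHX relation.

\begin{Proposition}\label{prop:xi}
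We have $\av(q(\xi))=4\kappa(n-1)\big(4\kappa(n+2)S-\av(|\nabla w|^2)\big)$.
\end{Proposition}

\begin{proof}
We first express $\B w$ algebraically. By the Bianchi identity, $(L_{ab}w)_{cdef}$ is symmetric in its last five indices. With \eqref{eq:L} this gives
\[
(L_{ab}w)_{vvvv}=(L_{av}w)_{bvvv}=2(r_{av}w)_{bvvv}-(L_{va}w)_{bvvv}.
\]
The last term is symmetric in $a,b$, so $(\eta w)_{ab}(v)=(r_{av}w)_{bvvv}-(r_{bv}w)_{avvv}$. Next,
\begin{align*}
(r_{av}w)_{bvvv}={}&-w(W_{av}e_b,v,v,v)+3\sigma_{cd}\,w_{avvc}\,w_{bvvd}\\
&-\kappa\big(\sigma_{ab}w_{vvvv}+\sigma_{vb}w_{avvv}+3\sigma_{av}w_{bvvv}\big),
\end{align*}
where the first term on the right is symmetric in $a,b$. Hence $\eta w=\xi-2\kappa\,\sigma w-4\kappa\zeta$, that is,
\begin{equation}\label{eq:Bw}
\B w=\xi-4\kappa\zeta,\qquad\zeta_{ab}(v)=\sigma_{av}w_{bvvv}-\sigma_{bv}w_{avvv}.
\end{equation}

We now compute the pairings with $\zeta$. We have $\tr\zeta=2w$. For every section $\theta$ of $\Lambda^2E^*\otimes\Sym^4E^*$,
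\[
\langle\theta,\zeta\rangle=2\langle\hat\theta,w\rangle,\qquad\text{where}\quad
\hat\theta(v)=\sigma_{ac}\,\theta_{av}(e_c,v,v,v).
\]
Thus $q(\theta,\zeta)=2\langle\tr\theta-2\hat\theta,w\rangle$. Polarizing the formulas for $\zeta$ and $\xi$, and using that contractions of $\sigma$ with two indices of $w$ vanish, we find
\[
\hat\zeta=\tfrac14(2n+3-1)\,w=\tfrac{n+1}2\,w,\qquad
\hat\xi(v)=3\,\sigma_{ab}\sigma_{cd}\,w_{avvc}\,w_{bvvd}=\tfrac12(\tr\xi)(v).
\]
Therefore $q(\zeta)=-2(n-1)|w|^2$ and $q(\xi,\zeta)=0$. By \eqref{eq:Bw},
\[
q(\xi)=q(\B w)+32\kappa^2(n-1)|w|^2 ,
\]
and the claim follows from Lemma \ref{lem:baston}(iii).
\end{proof}

\section{Characteristic numbers and local symmetry}\label{sec:numbers}

\subsection{Chern--Weil representatives}
We regard $W$ as a $2$-form with values in $\mathrm{End}(E)$, so that $W(z_{Aa},z_{Bb})=\varepsilon_{AB}W_{ab}$. Let $\Omega=\sum_j\omega_j^2$ be the Kraines form, where $\omega_j=g(I_j\cdot,\cdot)$ for a local quaternionic frame $I_1,I_2,I_3$.

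\begin{Lemma}\label{lem:forms}
The classes $4\pi^2u$, $4\pi^2P_1$ and $16\pi^4P_2$ are represented by the forms
\[
4\Omega,\qquad-\tfrac12\tr_EW^2,\qquad\tfrac54(\tr_EW^2)^2+\tr_EW^4 .
\]
\end{Lemma}

\begin{proof}
Let $\pm\ell$ and $\pm y_1,\dots,\pm y_n$ be the formal Chern roots of $H$ and $E$. Since $Q^\C=\Sym^2H$, we have $u=\ell^2$. By \eqref{eq:curv}, the curvature of $H$ is $\kappa\sum_j\omega_jI_j$. So $4\pi^2u$ is represented by $\kappa^2\Omega=4\Omega$.

Put $N_1=\ell^2+\sum y_i^2$ and $N_2=\ell^4+\sum y_i^4$. The Pontryagin roots of $TM$ are $\ell\pm y_i$, whence
\[
p_1=2(n-1)u+2N_1,\qquad p_1^2-2p_2=(2n-14)u^2+12uN_1+2N_2 .
\]
It follows that $P_1=N_1$ and $P_2=5N_1^2+2N_2$.

Extend the structure group from $\Sp(1)\cdot\Sp(n)$ to $G=\Sp(n,1)/\{\pm1\}$ if $\kappa>0$, and to $G=\Sp(n+1)/\{\pm1\}$ if $\kappa<0$. Then $N_j$ is the characteristic class of the $G$-invariant polynomial $\frac12\tr\big(\frac i{2\pi}F\big)^{2j}$, the trace being taken in $H\oplus E$. The sum of the Levi-Civita connection and the solder form is a $G$-connection. Since the torsion vanishes, its curvature is $R-R_0=W$. Computing $N_1$ and $N_2$ with this connection gives the result.
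\end{proof}

\begin{Lemma}\label{lem:numbers}
We have
\[
m_1=-\frac{S}{16n(2n+1)},\qquad
m_2=\frac{\av\big(5q(\Theta)+\frac16q(\xi)\big)}{256\,n(n-1)(2n+1)(2n-1)} .
\]
\end{Lemma}

\begin{proof}
The computation is pointwise. Write $w=\sum_\alpha\alpha^4$ as a finite sum of fourth powers of elements of $E^*$, and put $(\alpha\beta)=\sigma_{ab}\alpha_a\beta_b$. Then $|w|^2=\sum(\alpha\beta)^4$. For four such elements let
\[
X=(\alpha\beta)(\gamma\delta),\quad Y=(\alpha\gamma)(\delta\beta),\quad Z=(\alpha\delta)(\beta\gamma),\quad t=X+Y+Z .
\]
For a homogeneous quartic polynomial $F$ in $X,Y,Z$, let $[F]$ be its sum over $\alpha,\beta,\gamma,\delta$. A transposition of two of the letters $\beta,\gamma,\delta$ interchanges two of $X,Y,Z$ and changes all three signs. Hence $[F]$ is invariant under permutations of $X,Y,Z$. Set
\[
G_1=[X^3t],\qquad G_2=[X^2Yt],\qquad G_3=[XYZt].
\]
These are the Rozansky--Witten densities of the three loopless trivalent graphs on four vertices.

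\emph{The quadratic forms.} With $(\alpha\wedge\beta)_{ab}=\alpha_a\beta_b-\alpha_b\beta_a$ we have
\[
\Theta=\tfrac12\sum(\alpha\beta)^3\,\alpha\wedge\beta,\qquad
\xi=3\sum(\alpha\beta)\,(\alpha\wedge\beta)\otimes\alpha^2\beta^2 .
\]
Moreover $q(\alpha\wedge\beta,\gamma\wedge\delta)=4t$ and $\langle\alpha^2\beta^2,\gamma^2\delta^2\rangle=\frac16(Y^2-4YZ+Z^2)$. Therefore
\begin{equation}\label{eq:graphs}
q(\Theta)=G_1,\qquad q(\xi)=12G_2-24G_3 .
\end{equation}

\emph{The characteristic forms.} Let $z^{Aa}$ be the coframe dual to $z_{Aa}$, and put
\[
\varpi=\sigma_{ab}\,z^{1a}\wedge z^{2b},\qquad\varphi_\alpha=\alpha_a\alpha_b\,z^{1a}\wedge z^{2b}.
\]
Then $i\varpi$ is the K\"ahler form of a complex structure in $Q$. We have $W=\sum\varphi_\alpha\otimes M_\alpha$, where $\sigma(M_\alpha e_c,e_d)=\alpha_c\alpha_d$, and
\[
\tr_E(M_\alpha M_\beta)=-(\alpha\beta)^2,\qquad\tr_E(M_\alpha M_\beta M_\gamma M_\delta)=-XZ .
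\]
The usual formula for products of decomposable $(1,1)$-forms reads
\[
\varphi_{\alpha_1}\wedge\dots\wedge\varphi_{\alpha_k}\wedge\frac{\varpi^{2n-k}}{(2n-k)!}
=\det\big((\alpha_i\alpha_j)\big)\,\frac{\varpi^{2n}}{(2n)!}.
\]
The determinant is the square of a Pfaffian. It equals $(\alpha\beta)^2$ for $k=2$ and $t^2$ for $k=4$. Since $[X^2t^2]=G_1+2G_2$ and $[XZt^2]=2G_2+G_3$, we obtain
\begin{align*}
-\tfrac12\tr_EW^2\wedge\varpi^{2n-2}&=\frac{(2n-2)!}{(2n)!}\,\frac{|w|^2}2\,\varpi^{2n},\\
\big(\tfrac54(\tr_EW^2)^2+\tr_EW^4\big)\wedge\varpi^{2n-4}&=\frac{(2n-4)!}{(2n)!}\,\frac{5G_1+2G_2-4G_3}4\,\varpi^{2n}.
\end{align*}
By \eqref{eq:graphs}, $5G_1+2G_2-4G_3=5q(\Theta)+\frac16q(\xi)$.

It remains to replace $\varpi$ by $\Omega$. The mean value of $(\sum_i\lambda_i\omega_i)^{2j}$ over $\lambda\in S^2$ is $\Omega^j/(2j+1)$. So every $\Sp(1)$-invariant form $\phi$ of degree $4(n-j)$ satisfies
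\[
\phi\wedge(4\Omega)^j=(2j+1)(-4)^j\,\phi\wedge\varpi^{2j}.
\]
The forms $\tr_EW^k$ are $\Sp(1)$-invariant. Applying this identity with $j=n,n-1,n-2$ and using Lemma \ref{lem:forms} proves the lemma.
\end{proof}

\subsection{Proof of the main results}
We can now combine the results of Section \ref{sec:baston}.

\begin{Proposition}\label{prop:main}
With $T$ as in Proposition \ref{prop:theta} and $\kappa=\pm2$,
\[
256\,n(2n+1)\,\D(M)=\frac\kappa2\Big(\av\big(|\nabla R|^2\big)+\frac{15}{n-1}\,|T|\Big).
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:numbers},
\[
256\,n(2n+1)\,\D(M)=\frac{15}nS^2+32(n+2)S-\frac{15}{n-1}\av(q(\Theta))-\frac{\av(q(\xi))}{2(n-1)} .
\]
The first and third terms add up to $-\frac{15}{n-1}T$, and $-T=\frac\kappa2|T|$ by Proposition \ref{prop:theta}. By Proposition \ref{prop:xi} and $\kappa^2=4$, the other two terms add up to $2\kappa\av(|\nabla w|^2)=\frac\kappa2\av(|\nabla R|^2)$.
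\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:negative} and \ref{thm:positive}]
Proposition \ref{prop:main} gives the sign of $\D(M)$ and the estimate for $\nabla R$. It also shows that $\D(M)=0$ implies $\nabla R=0$. Conversely, if $\nabla R=0$, then $T=0$ by Proposition \ref{prop:theta}, and hence $\D(M)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hirzebruch}]
A compact Wolf space has defect zero by Theorem \ref{thm:positive}. If $M$ has the same numbers $m_1,m_2$, then $\D(M)=0$, and $M$ is locally symmetric by Theorem \ref{thm:negative}. Conversely, suppose that $M$ is locally symmetric. Its compact dual is a Wolf space with the opposite curvature tensor. The expressions in Lemma \ref{lem:numbers} are constant and even in $w$, so the two spaces have the same $m_1$ and $m_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $s$ be a nonzero section of $\Sym^4E^*$ with $\nabla^*\nabla s=\lambda s$. By \eqref{eq:q} we have $q(\eta s)\leq(1-\frac1n)\lambda^2|s|^2$. Lemma \ref{lem:baston}(iii) with $\kappa=2$ then gives
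\[
8(n-1)\lambda\leq\big(1-\tfrac1n\big)\lambda^2 .
\]
Thus $\lambda=0$ or $\lambda\geq8n$.

The metric is locally irreducible, not Ricci-flat and not locally symmetric. By Berger's classification \cite[Cor.~10.92]{Bes}, its holonomy group is all of $\Sp(1)\cdot\Sp(n)$. So $\Sym^4E^*$ has no nonzero parallel section, and $\av(|\nabla w|^2)\geq8nS$. Proposition \ref{prop:main} and Lemma \ref{lem:numbers} yield
\[
\D(M)\geq\frac{32nS}{256\,n(2n+1)}=-2n\,m_1(M).
\]
This number is positive because $w$ does not vanish identically.
\end{proof}

\begin{Remark}
The numbers $m_1,m_2$ of a Wolf space can be computed from its cohomology ring, which gives an independent check of the constants. One finds:
\[
\renewcommand{\arraystretch}{2}
\begin{array}{c|cccc}
 &\Gr_2(\C^{n+2})&\widetilde{\Gr}_4(\R^{n+4})&\mathrm G_2/\SO(4)&\mathrm E_8/\mathrm E_7\Sp(1)\\ \hline
m_1&-\dfrac{3(n+1)}{2n+1}&-\dfrac{9(n-1)}{2n+1}&-\dfrac73&-11\\
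m_2&\dfrac{(n+1)(47n+49)}{4n^2-1}&\dfrac{3(n-1)(137n-131)}{4n^2-1}&\dfrac{427}9&631
\end{array}
\]
Here $n=2$ and $n=28$ in the last two columns. In each case $\D=0$. For $\H P^n$, both $P_1$ and $P_2$ vanish.
\end{Remark}

\end{document}
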